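\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\dG}{\check G}
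\newcommand{\dJ}{\check J}
\newcommand{\dT}{\check T}
\newcommand{\dZ}{\check Z}
\newcommand{\series}[1]{[\![#1]\!]}
\newcommand{\lseries}[1]{(\!(#1)\!)}
\newcommand{\colim}{\varinjlim}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\res}{res}

\title{Non-abelian Contou-Carr\`ere duality via affine Springer fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a reductive group in characteristic zero. We construct a Fourier-Mukai transform from sheaves on the loop group of the regular centralizer of the dual group $\dG$ to sheaves on the stack of $G$-Higgs bundles on the punctured disc. On bounded below categories it is fully faithful over the whole Hitchin base. It is an equivalence over the generically regular semisimple locus, with no restriction on poles or on the singularities of cameral covers. The main step identifies the affinization of the universal affine Springer fiber of $G$ with the Cartier dual of the arc group of the regular centralizer of $\dG$.
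\end{abstract}

\maketitle

\section{Introduction}

\subsection{Extended abstract}

Contou-Carr\`ere proved that the loop group $L\Gm$ is its own Cartier dual \cite{Con94}. Thus $L\Gm$ parametrizes the line bundles on the classifying stack $BL\Gm$. Versions of this statement in families motivate the theory of Cartier duality over a base developed by Arinkin and Mundinger \cite{AM25}.

A reductive group $G$ provides the family of most interest for the Langlands program. A characteristic polynomial $a$ with coefficients in $R\lseries t$ determines commutative groups $J_a$ and $\dJ_a$ over $R\lseries t$, the regular centralizers of $G$ and of its Langlands dual $\dG$. Dhillon, Fedorov, and Pantev recently showed that the loop groups $LJ_a$ and $L\dJ_a$ are Cartier dual when $a$ has no pole and its cameral cover is smooth \cite[Theorem 8.1]{DFP26}. Using \cite{AM25}, they deduced the unramified local Langlands duality for Hitchin systems over that locus.

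When the cameral cover acquires singularities, the two loop groups need not be dual. In this paper we show that the duality is restored by replacing $BLJ_a$ with the stack $\cM_a$ of \emph{all} Higgs fields on the punctured disc with characteristic polynomial $a$, including those that are not regular. If the discriminant of $a$ does not vanish identically on any fiber, then $L\dJ_a$ parametrizes the line bundles on $\cM_a$, and the resulting Fourier-Mukai transform is an equivalence.

This is the classical limit of a central prediction of the ramified local geometric Langlands program. That prediction identifies bi-Whittaker D-modules on $L\dG$ with quasi-coherent sheaves on the stack of $G$-connections on the punctured disc. In the limit, connections become Higgs fields, and bi-Whittaker D-modules become sheaves on $L\dJ$.

\subsection{Summary of main results}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic zero. Write $\chi:\fg\to\fc$ for the adjoint quotient, $\Delta\in\OO(\fc)$ for the discriminant, and $\kappa:\fc\to\fg$ for the Kostant section. The regular centralizer $J\to\fc$ is the centralizer of $\kappa$. An invariant form identifies the adjoint quotients of $G$ and $\dG$, so $\dJ$ is also a group scheme over $\fc$. We write $L$ for loops and $L^+$ for arcs.

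Over the local Hitchin base $\cA=L^+\fc=\Spec A$ lies the universal affine Springer fiber
\[
\Spr=\{(a,g)\in\cA\times\Gr_G:\Ad_g^{-1}\kappa(a)\in L^+\fg\}.
\]
It contains $\Gr_J=LJ/L^+J$ as the open locus where $\Ad_g^{-1}\kappa(a)$ is regular. Some fibers of $\Spr$ have positive dimension, so it cannot be the Cartier dual of an affine group scheme. At the 0-level, our result says that its affinization is one.

\begin{theoremalpha}\label{main:A}
(Theorem \ref{thm:zero}, Corollary \ref{cor:zero})
There is a canonical isomorphism
\[
R\Gamma(\Spr,\omega_{\Spr/\cA})\simeq\OO(L^+\dJ).
\]
Hence $H^{>0}(\Spr,\OO)=0$, and $H^0(\Spr,\OO)$ is the ring of functions on the Cartier dual of $L^+\dJ\to\cA$.
\end{theoremalpha}

This is an analogue for arc spaces of the description of $\OO(\dJ)$ as the equivariant homology of $\Gr_G$ \cite{BFM05}.

Call a $k$-algebra $R$ \emph{tame} if every finite subset lies in a Noetherian subalgebra over which $R$ is flat. Noetherian algebras are tame, as is $A$. So are finitely presented algebras over tame ones. For $a\in\fc(R\lseries t)$ put
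\[
Y_a=L\fg\times_{L\fc}\Spec R,\qquad \cM_a=[Y_a/LG].
\]
We say that $a$ is \emph{generically regular semisimple} if $\Delta(a)$ is nonzero in $k(x)\lseries t$ for every $x\in\Spec R$. This condition removes a subset of infinite codimension from the Hitchin base.

In \S\ref{sec:poincare} we construct, for every $a$, a pairing $LJ_a\times L\dJ_a\to\Gm$ and a line bundle $\cP$ on $\cM_a\times L\dJ_a$ which extends it. The pairing need not be perfect.

\begin{example}
Take $G=GL_2$, $R=k\series s$, and the characteristic polynomial $y^2-(t-s)^2$. Restriction to the two branches identifies $LJ_a(R)=L\dJ_a(R)$ with the group of pairs $(u_+,u_-)$ of units of $R\lseries t$ which are congruent modulo $t-s$. The Contou-Carr\`ere symbol of $u_+$ with $t$ is a character of $LJ_a$. Modulo each power of $s$, it is the pairing with the single element $(t,1)$. Since $t\not\equiv1$ modulo $t-s$, this character does not come from $L\dJ_a(R)$.
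\end{example}

Let $\QCoh(\cM_a)^+$ consist of the complexes whose restriction to the Kostant section is bounded below. The following is our main result.

\begin{theoremalpha}\label{main:B}
(Theorems \ref{thm:ff}, \ref{thm:surj})
Let $R$ be tame and let $a\in\fc(R\lseries t)$. The Fourier-Mukai transform with kernel $\cP$,
\[
\Phi:\IndCoh(L\dJ_a)^+\to\QCoh(\cM_a)^+,
\]
is fully faithful and takes convolution to tensor product. If $a$ is generically regular semisimple, then $\Phi$ is an equivalence.
\end{theoremalpha}

Geometric duality is a consequence. For $G=\Gm$ it is the theorem of Contou-Carr\`ere.

\begin{theoremalpha}
(Corollary \ref{cor:pic})
Let $R$ be tame and let $a$ be generically regular semisimple. Then $\cP$ identifies $L\dJ_a(R)$ with the group of line bundles on $\cM_a$ trivialized along the Kostant section.
\end{theoremalpha}

We deduce Theorem \ref{main:B} from a statement on the disc. For $a\in\cA(R)$, let $\cH_a$ be the base change along $a$ of $\cH=[L^+\fg/L^+G]$.

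\begin{theoremalpha}\label{main:D}
(Theorem \ref{thm:disc})
Let $R$ be tame and let $a\in\cA(R)$. Then $\cP$ defines a fully faithful functor
\[
\IndCoh(\Gr_{\dJ_a})^+\to\QCoh(\cH_a).
\]
\end{theoremalpha}

Conjecture 1.1(ii) of \cite{DFP26} predicts an equivalence between coherent sheaves on the universal affine Springer fiber of $\dG$ and on $\cH$. It is proved there over the locus of smooth cameral covers. Theorem \ref{main:D} treats the open part $\Gr_{\dJ}$ over the whole Hitchin base. We do not extend $\cP$ to the non-regular points of the Springer fiber, as the full conjecture would require.

\subsection{Conventions}

Prestacks are functors on ordinary $k$-algebras. Derived schemes appear only through Lemma \ref{lem:basechange}. Categories of sheaves are stable $\infty$-categories, and functors between them are derived. Affine Grassmannians are \'etale quotients. Replacing a pairing by its inverse affects none of our statements, and we do not track such signs.

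\subsection*{Acknowledgments}

Integrating a $K_2$-valued class along a loop is an idea of Deligne and Brylinski \cite{Del91,BrD01}. The paving in \S\ref{ss:paving} is the classical analogue of the decomposition of monodromy-free opers in \cite{FG10}, and \S\ref{ss:fusion} uses the fusion of \cite{BD}. Theorem \ref{main:D} is modelled on the partial Fourier-Mukai transforms of \cite{Ari11,AF16}. Its proof relies on the strong Macdonald theorem \cite{FGT08}, which was applied to global Hitchin systems in \cite{FT13}.

\section{The Poincar\'e bundle}\label{sec:poincare}

In this section we construct a motivic class on the finite-dimensional stack $[\fg/G]\times_\fc\dJ$ and integrate it along loops.

\subsection{Regular centralizers}

Fix a Borel subgroup $TN$ with Lie algebra $\fb$. Let $W$ be the Weyl group, $\Lambda=X_*(T)=X^*(\dT)$, and $\dZ$ the center of $\dG$. Characters are written $e^\mu$. We use the following standard facts, for both $G$ and $\dG$; see \cite[\S\S1.2, 2.1--2.4]{Ngo10} and \cite{BFM05}.

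\begin{itemize}
\item[(J1)] The element $f=\kappa(0)$ is a sum of negative simple root vectors. The map $(g,a)\mapsto\Ad_g\kappa(a)$ restricts to an isomorphism $N\times\fc\simeq f+\fb$. It makes $G\times\fc$ a $J$-torsor over $\fg^{reg}$, whose complement has codimension at least $3$.

\item[(J2)] Let $s\in\Gm$ act on $\fg$ by $s^2$, and write $s\cdot a$ for the induced action on $\fc$. Then $\kappa(s\cdot a)=s^2\Ad_{2\check\rho(s)}\kappa(a)$. Thus $[\fg^{reg}/(G\times\Gm)]$ is the classifying stack of $J$ over $[\fc/\Gm]$.

\item[(J3)] The groups $J,\dJ$ are smooth and affine. Over the regular locus $\ft^{rs}\subset\ft$ they become $T,\dT$, equivariantly for $W$. Over the local ring $\OO_\alpha$ of $\ft$ at the generic point of a root hyperplane, their coordinate rings are
\[
\OO_\alpha[T]\big[(e^\alpha-1)/\alpha\big],\qquad\OO_\alpha[\dT]\big[(e^{\check\alpha}-1)/\alpha\big].
\]
If $P_1,\dots,P_r$ are homogeneous coordinates on $\fc$, then the maps $dP_i:\ft\to\ft^*=\Lie\dT$ form a basis of $\Lie\dJ$. The fiber $\dJ_0$ is the product of $\dZ$ and a unipotent group.

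\item[(J4)] The identification of $J_{\chi(\gamma)}$ with the centralizer of $\gamma\in\fg^{reg}$ extends to an equivariant homomorphism from $\chi^*J$ to the centralizer scheme over all of $\fg$.

\item[(J5)] The maps of jet schemes induced by $\chi$ are flat with geometrically integral fibers. For the zero fiber this is \cite[Appendix]{Mus01}, and the rest follows by homogeneity. In particular $\cH\to\cA$ is flat.
\end{itemize}

\subsection{Residues}

For a quasi-compact quasi-separated $k$-scheme $V$, let $\ZZ(j)^{mot}(V)$ be the motivic complex of Elmanto and Morrow \cite[Theorem 1.1]{EM}. It agrees with Bloch's complex on smooth schemes over a field. It satisfies the projective bundle formula and is rationally a summand of $K$-theory. In weight one and degrees $\le3$, it computes the cohomology of $\Gm[-1]$. Using the \'etale realization, put
\[
\ZZ(j)(V)=\operatorname{fib}\big(\QQ(j)^{mot}(V)\to R\Gamma_{\text{\'et}}(V,\QQ/\ZZ(j))\big).
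\]
Both terms satisfy \'etale descent, so $\ZZ(j)$ extends to stacks. In degrees $\le2$, the complex $\ZZ(1)$ is still $\Gm[-1]$.

For $V$ smooth over a field, $\ZZ(2)(V)$ is homotopy invariant. The coniveau spectral sequence, purity, and the Merkurjev--Suslin theorem give:
\begin{itemize}
\item[(M1)] $H^{\le1}(V,\ZZ(2))$ depends only on the generic points of $V$;
\item[(M2)] $H^2(V,\ZZ(2))$ is the subgroup of $K_2(k(V))$ on which all tame symbols vanish;
\item[(M3)] removing a closed subset of codimension $\ge3$ does not change $H^{\le4}(V,\ZZ(2))$.
\end{itemize}

Let $B$ be a $k$-algebra, $q\in B[t]$ a monic polynomial, and $B_q=\varprojlim B[t]/q^n$. Both $K$-theory \cite[V.7.5]{Wei13} and \'etale cohomology \cite[\S6]{BM21} satisfy formal gluing for the cover of $\mathbb P^1_B$ by $\Spec B_q$ and the complement of $\{q=0\}$. Hence so does $\ZZ(2)$. The boundary map and the projective bundle formula define
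\[
\res:\ZZ(2)(B_q[1/q])\to\ZZ(2)(\mathbb P^1_B)[1]\to\ZZ(1)(B)[-1].
\]
This map is natural in $B$ and comes with a nullhomotopy on $\ZZ(2)(B_q)$. It turns cocycles of degree $3$ into line bundles on $\Spec B$, and classes of degree $2$ into units.

By functoriality of $\mathbb P^1$, the induced map $H^3_{q=0}(B_q,\ZZ(2))\to B^\times$ is invariant under affine changes of $t$. It is a product over coprime factors of $q$, and the substitution $t=s^d$ raises it to the power $d$.

Take $q=t$. Then $\res$ defines a character of the functor $B\mapsto K_2^M(B\lseries t)$. Over a torsion-free base ring, every such character is a power of the Contou-Carr\`ere symbol \cite[\S8.2]{GO15}. Since $\res\{b,t\}=b^{\pm1}$ for $b\in k^\times$, ours is that symbol.

\subsection{The pairing and the line bundle}

Let $U$ be smooth over a field containing $k$. Let $H\to U$ be a smooth group scheme whose generic fibers are tori. Write $\widetilde\ZZ_H(U)$ for the fiber of the restriction $\ZZ(2)(H)\to\ZZ(2)(U)$ to the unit section.

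\begin{lemma}\label{lem:sheaf}
The complex $\widetilde\ZZ_H(U)$ lies in degrees $\ge2$. Hence $H^2\widetilde\ZZ_H$ is an \'etale sheaf.
\end{lemma}
\begin{proof}
By (M1) we may shrink $U$, and by descent we may then assume that $H$ is a split torus. Now $H$ is birational to $U\times\mathbb A^r$, so (M1) and homotopy invariance apply.
\end{proof}

Choose dual bases $\mu_i$ of $X^*(T)$ and $\lambda_i$ of $X^*(\dT)$. The symbol $\sum_i\{e^{\mu_i},e^{\lambda_i}\}$ on $T\times\dT$ is bilinear and $W$-invariant. By Lemma \ref{lem:sheaf}, it descends to a bilinear $\Gm$-invariant class $c$ on $J\times_\fc\dJ$ over the locus $\Delta\ne0$.

\begin{proposition}
The class $c$ extends to $H^2(J\times_\fc\dJ,\ZZ(2))$.
\end{proposition}
\begin{proof}
By (M2), we must show that the tame symbol of $c$ vanishes on the fiber over each generic point of $\{\Delta=0\}$. After the base change to $\OO_\alpha$, which has ramification index $2$, the class is a sum of symbols of units. So its tame symbol is a bilinear function with values in $\{\pm1\}$.

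By (J3), the component groups of the two fibers are those of $\ker e^\alpha$ and $\ker e^{\check\alpha}$. Since $\langle\alpha,\check\alpha\rangle=2$, at least one of them is trivial. Thus the tame symbol is trivial.
\end{proof}

For $a\in\fc(R\lseries t)$, define $\langle-,-\rangle=\res c:LJ_a\times L\dJ_a\to\Gm$. If $a$ lifts to $\ft^{rs}(R\lseries t)$, this is the Contou-Carr\`ere pairing of $LT$ with $L\dT$.

\begin{proposition}\label{prop:P}
There is a line bundle $\cP$ on $\cM_a\times_RL\dJ_a$, compatible with base change in $R$, with the following structures.
\begin{enumerate}
\item It is a commutative extension of $L\dJ_a$ by $\Gm$ over $\cM_a$.
\item It is split along the Kostant section. The automorphism group $LJ_a$ of that section acts on the splitting through $\langle-,-\rangle$.
\item These data are equivariant for the scaling action of $L\Gm$.
\item If $a\in\cA(R)$, there is a splitting $\tau$ over $\cH_a\times_RL^+\dJ_a$ which agrees with (2) along the Kostant section. In particular, $\cP$ descends to $\cH_a\times_R\Gr_{\dJ_a}$.
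\end{enumerate}
\end{proposition}
\begin{proof}
On schemes smooth over $[\fc/\Gm]$, the class $c$ defines a homomorphism $J\to H^2\widetilde\ZZ_{\dJ}$. By Lemma \ref{lem:sheaf}, this is a map $J[-2]\to\widetilde\ZZ_{\dJ}$. Apply it to the universal $J$-torsor of (J2). We obtain a cocycle $\mathbf p$ of degree $3$ in
\[
\ZZ(2)\big([(\fg^{reg}\times_\fc\dJ)/(G\times\Gm)]\big).
\]
It is trivialized along the Kostant section, where $J$ acts through $c$.

The same construction applies to the powers of $\dJ$. As $c$ is bilinear, it equips $\mathbf p$ with a commutative and associative multiplicative structure. No higher coherences arise, since pointed cocycles of degree $3$ form a groupoid by Lemma \ref{lem:sheaf}.

The schemes $\fg\times_\fc\dJ^n$ are smooth over $\fg$. So by (J1) and (M3), $\mathbf p$ and its multiplicative structure extend uniquely from $\fg^{reg}$ to $\fg$. Put $\cP=\res\mathbf p$. The nullhomotopy of $\res$ on $B\series t$ provides $\tau$.
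\end{proof}

\subsection{Scaling and the center}\label{ss:center}

By Proposition \ref{prop:P}(3), replacing $a$ with $a_n=t^n\cdot a$ does not change $\cM_a$, $L\dJ_a$, or $\cP$. We may therefore assume that $a\in\cA(R)$. Scaling then gives subgroups $K_n=L^+\dJ_{a_n}\subset L\dJ_a$ and a presentation
\[
[Y_a/L^+G]=\colim_n\cH_{a_n}.
\]
Let $\tau_n$ be the splitting of $\cP$ over $\cH_{a_n}\times K_n$.

\begin{lemma}\label{lem:center}
\begin{enumerate}
\item The $K_n$ decrease, and their intersection is $L^+\dZ$.
\item The splittings $\tau_n$ and $\tau_{n+1}$ agree on $\cH_{a_n}\times K_{n+1}$.
\item In the resulting trivialization over $Y_a\times L^+\dZ$, the group $LG$ acts on $\cP$ through a function $b:\Gr_G\times L^+\dZ\to\Gm$. It induces an isomorphism
\[
\colim_{Z\subset\Gr_G}R\Gamma(Z,\OO)^*\simeq\OO(L^+\dZ).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Apply (J4) for $\dG$ to the element $t^{2n}\check\kappa(a)$. It shows that the inclusion $L\dJ_a\subset L\dG$ takes $K_n$ into $L^+\dG$. Thus $K_n\subset K_0$, and likewise $K_{n+1}\subset K_n$. By equivariance, the homomorphism of (J4) has central image at $0$. So $K_n$ is central modulo $t^{2n}$, and the claim follows.

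(2) By homotopy invariance, the restriction of $\mathbf p$ to $[\fg/(G\times\Gm)]\times\dZ$ is pulled back from $B(G\times\Gm)\times\dZ$. So over $L^+\dZ$, the bundle $\cP$ has a trivialization extending $\tau_0$, in which $LG\times L\Gm$ acts through a pairing $b$ with $L^+\dZ$. This pairing is trivial on $L^+G$.

Evaluating at an element of $\ft^{rs}$ shows that $b|_{LT}$ is the Contou-Carr\`ere pairing. Evaluating at $f$ shows that $b$ is trivial on the elements $(2\check\rho(s),s)$. Since $e^{2\check\rho}$ is trivial on $\dZ$, it follows that $b$ is trivial on $L\Gm$. Hence all the $\tau_n$ agree over $L^+\dZ$.

It remains to compare $\tau_0$ and $\tau_1$ for the universal $a$. Their ratio is a family of characters of $K_1$ over the reduced scheme $L^+\fg$. The group $K_1$ is pro-smooth. By (J3), its fibers are products of $\dZ$ with pro-unipotent groups. So the ratio is $1$.

(3) The components of $\Gr_G$ are indexed by $\pi_1(G)=X^*(\dZ)$. The neutral one is the product of $\Gr_{G_{sc}}$ and the neutral component of the Grassmannian of the connected center. The first factor is the union of its Schubert varieties, each of which has $R\Gamma(\OO)=k$; see \cite[\S4.5]{BD} and \cite[Chapter 8]{Kum02}. The Lie algebras of the centers of $G$ and $\dG$ are dual. So our description of $b|_{LT}$ identifies the set of components, together with the second factor, with the Cartier dual of $L^+\dZ$.
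\end{proof}

\section{0-duality}

In this section we prove Theorem \ref{main:A}. A paving of $\Spr$ shows that the comparison map is injective. Its image contains $\OO(\dJ)$, and fusion shows that the image is a differential subalgebra.

\subsection{The comparison map}

The ring $A$ is the union of the polynomial rings $A_m$ of functions on $m$-jets of $\fc$. A separated finitely presented $A$-scheme $Z$ descends to some $A_m$. We write $\omega_Z$ for the pullback of its relative dualizing complex over $A_m$. We call the difference between its dimension at that level and $\dim A_m$ the \emph{relative dimension} of $Z$.

The ind-scheme $\Spr$ is a union of finitely presented projective $A$-schemes $Z$. Put
\[
D=R\Gamma(\Spr,\omega_{\Spr/\cA})=\colim_ZR\Gamma(Z,\omega_Z)=\colim_ZR\Gamma(Z,\OO)^\vee.
\]
A point of $\Spr$ is a point of $\cH$ identified with the Kostant section over the punctured disc. The ratio of the splittings in parts (2) and (4) of Proposition \ref{prop:P} is therefore a function
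\[
\psi:\Spr\times_\cA L^+\dJ\to\Gm.
\]
It is multiplicative in $L^+\dJ$ and extends the pairing with $\Gr_J$. Equivalently, $\psi$ is the residue of $\mathbf p$, regarded as a class with supports at $t=0$. As $\OO(L^+\dJ)$ is flat over $A$, the function $\psi$ defines a map $\beta:D\to\OO(L^+\dJ)$.

\begin{theorem}\label{thm:zero}
The map $\beta$ is an isomorphism.
\end{theorem}

Let $\Delta_0\in A$ be the constant term of $\Delta$, and put $\cA^\circ=\{\Delta_0\neq0\}$. Over $\cA^\circ$ we have $\Spr=\Gr_J$. Over the \'etale cover $L^+\ft^{rs}\to\cA^\circ$, the function $\psi$ is the Contou-Carr\`ere pairing of $\Gr_T$ with $L^+\dT$. This pairing is perfect, so \emph{$\beta$ is an isomorphism over $\cA^\circ$}.

\subsection{A paving}\label{ss:paving}

Order the dominant coweights in a sequence $\preceq$ along which a $W$-invariant Euclidean norm is nondecreasing. For dominant $\lambda$, put
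\[
N_\lambda=\Ad_{t^\lambda}L^+N,\qquad\fb_\lambda=\Ad_{t^\lambda}L^+\fb,\qquad j_\lambda=\prod_{\alpha>0}\alpha^{\langle\alpha,\lambda\rangle}\in\OO(\ft)^{W_\lambda}.
\]
The orbit $L^+N\cdot t^\lambda\subset\Gr_G$ is the finite-dimensional affine space $L^+N/N_\lambda$. Let $S_\lambda$ be the intersection of $\Spr$ with the product of $\cA$ and this orbit. By (J1),
\[
S_\lambda=(f+\fb_\lambda)/N_\lambda.
\]
For $\gamma\in f+\fb_\lambda$, the element $\gamma(0)$ lies in the parabolic subalgebra $\mathfrak p^-$ on which $\lambda$ has weights $\le0$. Taking invariants of its Levi component defines a map $S_\lambda\to\ft/W_\lambda$.

\begin{lemma}\label{lem:paving}
The $S_\lambda$ stratify $\Spr$, and each union $S_{\preceq\lambda}$ is closed. The scheme $S_\lambda$ is affine, integral, formally smooth over $k$, and of relative dimension $0$. It is \'etale over $\cA^\circ$, where it is the set of points $t^{W\lambda}$ of $\Gr_T$. Under the trace form, $\omega_{S_\lambda}=j_\lambda^{-1}\OO_{S_\lambda}$.
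\end{lemma}
\begin{proof}
Write a field-valued point of $\Spr$ as $(a,nt^\lambda)$ with $n\in LN$. The element $\Ad_n^{-1}\kappa(a)$ lies in $(f+L\fb)\cap\Ad_{t^\lambda}L^+\fg$. This forces $\lambda$ to be dominant, and then the intersection is $f+\fb_\lambda\subset f+L^+\fb$. By (J1), $n\in L^+N$. Thus $S_\lambda$ is, as a set, the part of $\Spr$ in the Schubert cell of $\lambda$. This proves the first claim.

The map $L^+N\to L^+N/N_\lambda$ has a section. So $S_\lambda$ is a retract of $f+\fb_\lambda$, hence integral and formally smooth.

Inside $\cA\times L^+N/N_\lambda$, the scheme $S_\lambda$ is the zero locus of a section of a bundle with fiber $L^+\fb/\fb_\lambda$. Its vertical derivative at $\gamma$ is $\operatorname{ad}\gamma$, acting on
\[
\Lie L^+N/\Lie N_\lambda=L^+\fb/\fb_\lambda=L^+\fg/(L^+\fg\cap\Ad_{t^\lambda}L^+\fg).
\]
Filter this space by powers of $t$. The $i$th piece is a representation of $\mathfrak p^-$ whose weights are the roots $\alpha$ with $\langle\alpha,\lambda\rangle>i$. So the determinant is $j_\lambda$. This gives \'etaleness, the dimension, and the formula for $\omega$.

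Finally, $f+h$ is conjugate to $h\in L^+\ft^{rs}$ by an arc in the opposite unipotent group, and such arcs fix $t^\lambda\in\Gr_G$. So the point $f+h$ of $S_\lambda$ is $t^\lambda\in\Gr_T$. By irreducibility, the fiber of $S_\lambda$ is the $W$-orbit of this point.
\end{proof}

\begin{corollary}\label{cor:omega}
For every finitely presented closed $Z\subset\Spr$, the complex $\omega_Z$ lies in degrees $\ge0$, and $H^0\omega_Z$ has no $\Delta_0$-torsion.
\end{corollary}
\begin{proof}
The relative dimension of $Z$ is at most $0$, and that of $Z\cap\{\Delta_0=0\}$ is negative.
\end{proof}

\begin{proposition}\label{prop:inj}
The complex $D$ lies in degree $0$, and $\beta$ is injective.
\end{proposition}
\begin{proof}
Let $D_{\preceq\lambda}$ be the colimit of $R\Gamma(Z,\omega_Z)$ over the $Z$ with support $S_{\preceq\lambda}$. These complexes exhaust $D$. The graded piece is
\[
D_\lambda=\colim_ZR\Gamma(U_Z,\omega_Z),\qquad U_Z=Z\setminus S_{\prec\lambda}.
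\]
Each $U_Z$ is a nilpotent thickening of $S_\lambda$. By formal smoothness it retracts onto $S_\lambda$ as a $k$-scheme. So it embeds in some
\[
U'=S_\lambda\times\Spec k[x_1,\dots,x_n]/(x_1,\dots,x_n)^l.
\]

The $L^+G$-torsor $L(G\times\fc)\times_{L\fg}L^+\fg$ over $\Spr$ is formally smooth over $k$, because $G\times\fc\to\fg$ is smooth and affine. This torsor is trivial on $S_\lambda$, hence on $U_Z$. Therefore $U_Z\to\Spr$ extends to $U'$. The extension is a finite map $U'\to U_{Z'}$ for some larger $Z'$ with the same support.

Thus the transition map factors through $R\Gamma(U',\omega_{U'})$, which is an iterated extension of copies of $\omega_{S_\lambda}$. It follows that $D_\lambda$ lies in degree $0$ and is torsion-free over $A$. The same then holds for $D_{\preceq\lambda}$ and $D$. As $\beta$ is an isomorphism over $\cA^\circ$, it is injective.
\end{proof}

From now on we regard $D$ as a submodule of $\OO(L^+\dJ)$.

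\begin{proposition}\label{prop:zerojets}
The module $D$ contains $\OO(\dJ)$.
\end{proposition}
\begin{proof}
Over $\ft^{rs}$, write $\phi\in\OO(\dJ)$ as a $W$-invariant sum $\sum c_\mu e^\mu$. Let $\lambda$ be the last dominant coweight with $c_\lambda\ne0$. We argue by induction on $\lambda$.

Fix $\alpha>0$ and put $n=\langle\alpha,\lambda\rangle$. Since $\lambda$ has maximal norm among the exponents, the terms of $\phi$ with exponents in $\lambda+\ZZ\check\alpha$ add up to $e^{s_\alpha\lambda}p(e^{\check\alpha})$. Here $p$ is a polynomial of degree $n$ with leading coefficient $c_\lambda$. By (J3), $p(1+\alpha y)$ lies in $\OO_\alpha[y,(1+\alpha y)^{-1}]$, and so in $\OO_\alpha[y]$ by Gauss's lemma. Hence $c_\lambda\alpha^n\in\OO_\alpha$. As this holds for all $\alpha$, we get $c_\lambda j_\lambda\in\OO(\ft)^{W_\lambda}$.

By Lemma \ref{lem:paving}, $c_\lambda$ is a section of $\omega_{S_\lambda}$. Lift its image in $D_\lambda$ to $\xi\in D_{\preceq\lambda}$. As a function on $L^+\dT$, the element $\xi$ equals $\sum_{\mu\in W\lambda}c_\mu e^\mu$ plus terms whose $\dT$-weights lie in earlier orbits.

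Loop rotation preserves $D_{\preceq\lambda}$, and the weight zero part of $\OO(L^+\dJ)$ is $\OO(\dJ)$. So the weight zero part $\xi_0$ of $\xi$ lies in $D\cap\OO(\dJ)$. It has the same leading terms as $\phi$, and the induction hypothesis applies to $\phi-\xi_0$.
\end{proof}

\subsection{Fusion}\label{ss:fusion}

Let $\partial$ be the canonical derivation of the ring of functions on the arc space $L^+\dJ$.

\begin{proposition}\label{prop:fusion}
The submodule $D$ is closed under products and under $\partial$.
\end{proposition}
\begin{proof}
Work over $k[x]$ with $q=t(t-x)$, and replace $B\series t$ by $B_q$ in all definitions. We obtain a base $\cA'$, an ind-scheme $\Spr'$, a group $K'$ of arcs in $\dJ$, and a map $\beta':D'\to\OO(K')$. After inverting $x$, everything is a product over the two points, and $\beta'=\beta\otimes\beta$.

We claim that the derived restriction of $\beta'$ to $x=0$ is $\beta$. Given a finitely presented closed $Z'\subset\Spr'$, we must find $Z''\supset Z'$ such that sections of $\OO_{Z''}$ killed by $x$ vanish on $Z'$. Choose $l$ such that $x^{l-1}$ kills all $x$-power torsion in $\OO_{Z'}$. When $x$ is nilpotent we have $B_q=B\series t$. So over $k[x]/x^l$ the family $\Spr'$ is constant, and there are $Z$ and $Z''\supset Z'$ with
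\[
Z'\cap\{x^l=0\}\subset Z\times\Spec k[x]/x^l\subset Z''.
\]
A section of $\OO_{Z''}$ killed by $x$ is divisible by $x^{l-1}$ on the middle scheme. On $Z'$ it therefore has the form $x^{l-1}y$ with $x^ly=0$, so it vanishes. This proves the claim.

Let $C$ be the cone of $\beta'$. By the claim and Proposition \ref{prop:inj}, $C\otimes^L_{k[x]}k$ is the module $\OO(L^+\dJ)/D$ in degree $0$. Hence $H^0C$ has no $x$-torsion.

A function $\phi$ on $L^+\dJ$ gives functions $\phi^{(0)}$ and $\phi^{(x)}$ on $K'$, by Taylor expansion at $0$ and at $x$. Take $\phi_1,\phi_2\in D$, and recall that $1\in D$. The regular functions
\[
\phi_1^{(0)}\phi_2^{(x)},\qquad\big(\phi_1^{(x)}-\phi_1^{(0)}\big)/x
\]
lie in the image of $\beta'$ after inverting $x$. Thus they vanish in $H^0C$. At $x=0$ they become $\phi_1\phi_2$ and $\partial\phi_1$, which therefore lie in $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
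As a differential algebra, $\OO(L^+\dJ)$ is generated by $\OO(\dJ)$. Combine Propositions \ref{prop:inj}, \ref{prop:zerojets}, and \ref{prop:fusion}.
\end{proof}

\begin{corollary}\label{cor:zero}
The complex $R\Gamma(\Spr,\OO)$ lies in degree $0$, and $\psi$ identifies it with the ring of functions on the Cartier dual of $L^+\dJ$.
\end{corollary}
\begin{proof}
We have $R\Gamma(\Spr,\OO)=R\!\Hom_A(D,A)$. The ring $\OO(\dJ)$ is free over $\OO(\fc)$ \cite{BFM05}, and $\OO(L^+\dJ)$ is a polynomial ring over $A\otimes_{\OO(\fc)}\OO(\dJ)$. So $D$ is free over $A$. By \cite[\S3.1]{AM25}, its linear dual is the coordinate ring of the Cartier dual.
\end{proof}

\section{Categorical 1-duality}

We first treat the disc, where Theorem \ref{thm:zero} for the \emph{dual} group provides a form of Serre duality. We then pass to the punctured disc by allowing poles of increasing order.

\subsection{Sheaves on ind-schemes}

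Let $R$ be tame and let $V$ be $\Gr_{\dJ_a}$ or $L\dJ_a$. Write $V=\colim Z$, where $Z$ runs over the finitely presented closed subschemes of $\Gr_{\dJ_a}$, or over their preimages. Put
\[
\cD(V)=\colim_{i_*}\QCoh(Z)=\varprojlim_{i^!}\QCoh(Z).
\]
An object $N$ lies in degrees $\ge0$ if all the $i_Z^!N$ do. We always have $N=\colim i_{Z*}i_Z^!N$.

The transition maps are locally flat pullbacks of closed embeddings of Noetherian schemes. Consequently $\cD(V)^{\ge0}$ contains each $\QCoh(Z)^{\ge0}$ and is closed under filtered colimits. As in \cite[\S5.4]{AM25}, the bounded below part of $\cD(V)$ is $\IndCoh(V)^+$.

The ind-scheme $L\dJ_a$ is ind-affine. So the heart of $\cD(L\dJ_a)$ consists of discrete $\OO(L\dJ_a)$-modules, and the functor $\Gamma$ is t-exact and conservative on bounded below objects.

\begin{lemma}\label{lem:basechange}
Let $R$ be a tame $A$-algebra. The derived base changes of $\Gr_{\dJ}\to\cA$ and $L\dJ|_\cA\to\cA$ to $R$ agree, as ind-objects, with the classical ones. Thus $\cD$ of either base change is the category of $R$-modules in $\cD$ of the universal family.
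\end{lemma}
\begin{proof}
It suffices to treat $X=\Gr_{\dJ}$, since the loop group is flat over it. Let $U$ be an affine open in some $Z\subset X$, and embed $U$ in $\mathbb A^n_A$. As $X\to\cA$ is formally smooth, $U\to X$ extends to the formal completion of $\mathbb A^n_A$ along $U$.

Over a Noetherian ring, and hence over a tame one, derived formal completions are classical by the Artin--Rees lemma; compare \cite[\S6.8]{GR14}. Apply this over $A$ and over $R$. It follows that $U\otimes^L_AR\to X\otimes^L_AR$ factors through a classical scheme.

So the relative cotangent complex of $X_R\to X\otimes^L_AR$ is pro-zero in each degree. By induction on Postnikov towers, this map is an equivalence on points with values in truncated quasi-compact separated derived schemes. Each $Z\otimes_A^LR$ is truncated, because the rings $A_m$ are regular. The lemma follows.
\end{proof}

By the lemma, derived fiber products of these groups are classical. So the group law makes $\cD(V)$ symmetric monoidal under convolution, with unit the structure sheaf $\OO_e$ of the unit section.

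By (J5), $Y_a$ is a union of flat $R$-schemes. We may therefore define
\[
\Phi:\cD(L\dJ_a)\to\QCoh(\cM_a),\qquad\Phi(N)=\pr_*(\cP\otimes N),
\]
first for $N\in\QCoh(Z)$ and then by colimits. By Proposition \ref{prop:P}, $\Phi$ is symmetric monoidal, and the restriction of $\Phi(N)$ to the Kostant section is $\Gamma(N)$. The same formula defines $\Phi:\cD(\Gr_{\dJ_a})\to\QCoh(\cH_a)$.

\subsection{The disc}

\begin{theorem}\label{thm:disc}
Let $R$ be tame and $a\in\cA(R)$. For $M,N\in\cD(\Gr_{\dJ_a})$ with $N$ bounded below, the map $\Hom(M,N)\to\Hom(\Phi M,\Phi N)$ is an isomorphism.
\end{theorem}

Until the end of the proof we work over $\cA$ and put $X=\Gr_{\dJ}$. This is open in the universal affine Springer fiber $\Spr_{\dG}$ of the dual group.

Global sections on $\cH$ do not commute with colimits, so we renormalize. Let $\cQ$ be the category of $\OO(L^+\fg)$-modules in the ind-completion of the bounded derived category of finite-dimensional representations of $L^+G$. It is rigid symmetric monoidal. The functor $\cQ\to\QCoh(\cH)$ is t-exact and is an equivalence on bounded below objects.

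We use the analogous categories for products over $\cA$, and we write $\Gamma_\cH$ for the pushforward along $\cH$, which is now continuous. The line bundle $\cP$ on $\cH\times_\cA Z$ descends to a quotient stack of finite type, so it is an invertible object of the renormalized category. We obtain continuous $A$-linear functors
\[
\Phi:\cD(X)\to\cQ,\qquad\Psi:\cQ\to\cD(X),\qquad\Psi(\cF)=\colim_Z\Gamma_\cH(\cF\otimes\cP^{-1}\otimes\omega_Z).
\]
The functor $\Phi$ is left t-exact, because $\cH$ is flat over $A$ and every $A$-module is a filtered colimit of modules of finite projective dimension.

Put $F=\Psi(\OO)$. By Corollary \ref{cor:omega} and flat base change, $F$ lies in degrees $\ge0$, and
\begin{equation}\label{eq:F}
i_Z^!F=\Gamma_\cH(\cP^{-1}\otimes\omega_Z).
\end{equation}
In particular $e^!F=R\Gamma(\cH,\OO)$, so the section $1$ gives a map $u:\OO_e\to F$.

By Lemma \ref{lem:basechange}, the map $(z,x)\mapsto(z,zx)$ is an automorphism of the derived product $Z\times_\cA X$ over $Z$. It preserves the relative dualizing complex. This change of variables and the multiplicativity of $\cP$ give
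\[
\Psi\Phi(N)\simeq F*N.
\]
Write $u_N=u*N:N\to\Psi\Phi(N)$.

\begin{lemma}\label{lem:retraction}
The cone $F'$ of $u$ satisfies $e^!F'=0$, and $u$ has a retraction $r:F\to\OO_e$.
\end{lemma}
\begin{proof}
On cohomology, $e^!(u)$ is the algebra homomorphism
\[
\Ext^*(\OO_e,\OO_e)\to H^*(\cH,\OO)
\]
induced by $\Phi$. The exponential identifies the completion of $X$ along $e$ with that of $\Lie X$. So the source is the exterior algebra over $A$ on $\Lie X$. By (J3), this module has basis $t^{-n}dP_i$ with $n\ge1$.

The target is $H^*(\fg\series t,\fg;\OO(L^+\fg))$. The strong Macdonald theorem \cite[Theorem B]{FGT08} says that this is the exterior algebra over $A$ freely generated by the $1$-cocycles
\[
E_{i,n}(\xi)(\gamma)=\operatorname{Res}\,t^{-n}\,\langle dP_i(\gamma),d\xi\rangle,\qquad n\ge1.
\]
We claim that $t^{-n}dP_i$ maps to $\pm E_{i,n}$. As $H^1(\cH,\OO)$ is free, we may check this after base change to $L^+\ft^{rs}$. There $\cH$ becomes $BL^+T$, and the claim is the formula $\langle\exp\xi,1+\varepsilon v\rangle=1\pm\varepsilon\operatorname{Res}\langle v,d\xi\rangle$ for the Contou-Carr\`ere pairing. Hence $e^!F'=0$.

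It follows that each $i_Z^!F'$ is a pushforward from $Z\setminus e$. The cohomology sheaves of $i_Z^!\OO_e$ are killed by the ideal of $e$, so this complex is derived complete along $e$. Therefore
\[
\Hom(F',\OO_e)=\varprojlim_Z\Hom(i_Z^!F',i_Z^!\OO_e)=0,
\]
and $u$ splits.
\end{proof}

Since $X$ is not ind-proper, there is no trace map $\Phi\Psi\to\mathrm{id}$. Theorem \ref{thm:zero} yields a map in the other direction.

\begin{lemma}\label{lem:eta}
There is an $A$-linear natural transformation $\eta:\mathrm{id}\to\Phi\Psi$ such that $\eta_\OO=\Phi(u)$. Over $\cA^\circ$ it satisfies $\eta_{\Phi N}=\Phi(u_N)$, naturally in $N$.
\end{lemma}
\begin{proof}
The identity functor has kernel $\delta_*\OO$, where $\delta:\cH\to\cH\times_\cA\cH$ is the diagonal. This kernel lies in degree $0$. The kernel of $\Phi\Psi$ is
\[
\cK=\colim_Z\pr_*(\cP_1\otimes\cP_2^{-1}\otimes\omega_Z).
\]
By Corollary \ref{cor:omega}, $\cK$ lies in degrees $\ge0$ and $H^0\cK$ has no $\Delta_0$-torsion. We need a map $\delta_*\OO\to H^0\cK$.

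The regular locus of $\cH$ is $BL^+J$. Along the product of the Kostant sections, our two sheaves become $\OO(L^+J)$ and $H^0(X,\omega)$.

Over $\cA^\circ$, all of $\cH$ is regular and $X$ is ind-finite. So there the trace defines $\epsilon:\cK\to\delta_*\OO$. We have $\epsilon_{\Phi N}\circ\Phi(u_N)=\mathrm{id}$, because $u_N$ is induced by the diagonal section of $Z\times X\to Z$, along which the trace is the identity. On Kostant sections, $\epsilon$ is the map $H^0(X,\omega)\to\OO(L^+J)$ defined by the Contou-Carr\`ere pairing. This is the map $\beta$ for $\dG$. Define $\eta=\epsilon^{-1}$ over $\cA^\circ$.

By Theorem \ref{thm:zero} for $\dG$, this map extends over all of $\cA$ as
\[
\OO(L^+J)\xrightarrow{\ \beta^{-1}\ }H^0(\Spr_{\dG},\omega)\to H^0(X,\omega).
\]
The extension is equivariant because its target has no $\Delta_0$-torsion. So $\eta$ is defined on $\cH^{reg}\times_\cA\cH^{reg}$.

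To extend it further, choose $h\in\OO(\fg)$ which vanishes outside $\fg^{reg}$ and equals $1$ on $\kappa(\fc)$. Let $h_1,h_2$ be its two pullbacks to $C=\OO(L^+\fg\times_\cA L^+\fg)$. By (J5), $h_1h_2$ is a nonzerodivisor and $C/h_1h_2$ is flat over $A$. Hence $(h_1h_2,\Delta_0)$ is a weakly regular sequence on $C\otimes_AH^0\omega_Z$. Both elements vanish outside the regular locus. So sections of $H^0\cK$ extend uniquely from that locus, and so does $\eta$.

Finally, $\eta_\OO$ and $\Phi(u)$ are global sections of $H^0\cK$ which agree over $\cA^\circ$. Thus they are equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
Put $\theta_N=\Phi(r*N)\circ\eta_{\Phi N}$. This is an $A$-linear endomorphism of $\Phi$. It therefore comes from an endomorphism of the kernel $\cP$, that is, from a function on $\cH\times_\cA X$. By Lemma \ref{lem:eta}, this function equals $1$ over $\cA^\circ$. By Lemma \ref{lem:paving} and flatness of $\cH$, every point of $\cH\times_\cA X$ is a specialization of a point over $\cA^\circ$. So $\theta$ is invertible.

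For any $\phi:\OO\to\Phi N$, naturality of $\eta$ gives
\[
\theta_N\circ\phi=\Phi\big((r*N)\circ\Psi(\phi)\circ u\big).
\]
Thus $\Ext^*(\OO_e,N)\to\Ext^*(\OO,\Phi N)$ is surjective for every $N$.

Let $U\subset Z$ be an affine open disjoint from $e$, and let $N$ be the pushforward of $\omega_U$. Then $\Ext^*(\OO_e,N)=0$, so
\[
R\Gamma(\cH\times_\cA U,\cP\otimes\omega_U)=0.
\]
After inversion on $X$, formula \eqref{eq:F} shows that every $i_Z^!F$ vanishes outside $e$. So does $i_Z^!F'$. But $i_Z^!F'$ is a pushforward from $Z\setminus e$, so $F'=0$.

Therefore $\Psi\Phi\simeq\mathrm{id}$. Since $r$ and $\theta$ are now invertible, so is every $\eta_{\Phi N}$. By naturality of $\eta$, a map $\phi:\Phi M\to\Phi N$ is then determined by $\Psi(\phi)$. In the sequence
\[
\Ext^*(M,N)\to\Ext^*(\Phi M,\Phi N)\to\Ext^*(\Psi\Phi M,\Psi\Phi N),
\]
the second map is thus injective and the composite is bijective. Hence $\Phi:\cD(X)\to\cQ$ is fully faithful.

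Passing to $R$-modules preserves full faithfulness. Maps into a bounded below object are the same in $\cQ$ and in $\QCoh(\cH)$. The theorem now follows from Lemma \ref{lem:basechange} and flatness of $\cH$.
\end{proof}

\subsection{The punctured disc}

\begin{theorem}\label{thm:ff}
Let $R$ be tame and $a\in\fc(R\lseries t)$. For $M,N\in\cD(L\dJ_a)$ with $N$ bounded below, the map $\Hom(M,N)\to\Hom(\Phi M,\Phi N)$ is an isomorphism.
\end{theorem}
\begin{proof}
We use the notation of \S\ref{ss:center}. Let $p_n:L\dJ_a\to\Gr_{\dJ_{a_n}}$ be the quotient by $K_n$. Then $\Phi(M)|_{\cH_{a_n}}=\Phi(p_{n*}M)$ and $p_n^*p_{n*}M=M*\OO_{K_n}$. The splitting $\tau_n$ is a section of $\Phi(\OO_{K_n})$ over $\cH_{a_n}$. By adjunction and Theorem \ref{thm:disc}, the composite
\[
\Hom(M*\OO_{K_n},N)\to\Hom_{\cM_a}(\Phi M\otimes\Phi\OO_{K_n},\Phi N)\xrightarrow{\tau_n}\Hom_{\cH_{a_n}}(\Phi M,\Phi N)
\]
is an isomorphism.

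Put $E=\OO_{L^+\dZ}$. By parts (1) and (2) of Lemma \ref{lem:center}, we may pass to the limit over $n$. Thus the composite
\[
\Hom(M*E,N)\to\Hom_{\cM_a}(\Phi M\otimes\Phi E,\Phi N)\to\Hom_{[Y_a/L^+G]}(\Phi M,\Phi N)
\]
is an isomorphism.

The second arrow is also an isomorphism. Indeed, the fibers of $[Y_a/L^+G]\to\cM_a$ are $\Gr_G$. So this arrow is the limit, over points $\Spec B\to\cM_a$, of maps
\[
\Hom_B\big(M_B\otimes\OO(L^+\dZ),N_B\big)\to\varprojlim_{Z\subset\Gr_G}\Hom_B\big(M_B\otimes R\Gamma(Z,\OO)^*,N_B\big).
\]
Here $M_B$ and $N_B$ are the pullbacks of $\Phi M$ and $\Phi N$. These maps are isomorphisms by Lemma \ref{lem:center}(3).

So the theorem holds for the pair $(M*E,N)$. A free resolution of $k$ over $\OO(L^+\dZ)$ exhibits $\OO_e$ as a colimit of sums of copies of $E$. Hence $M$ is a colimit of sums of copies of $M*E$, and the theorem holds for $(M,N)$.
\end{proof}

\begin{theorem}\label{thm:surj}
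If $R$ is tame and $a$ is generically regular semisimple, then every $\cF\in\QCoh(\cM_a)^+$ has the form $\Phi N$ with $N$ bounded below.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:ff}, the essential image is closed under cones and retracts. It is also closed under filtered colimits whose restrictions to the Kostant section are uniformly bounded below.

Suppose first that $a$ is isotrivial, in the sense of \S\ref{ss:tori}. By Proposition \ref{prop:descent}, the restriction $\rho:\QCoh(\cM_a)\to\QCoh(BLJ_a)$ is fully faithful. So it suffices to show that $\rho\cF$ is in the image of the fully faithful functor $\rho\Phi$.

By Lemma \ref{lem:tori}, $LJ_a$ is a union of flat $R$-schemes. Hence the truncations of the complex underlying $\rho\cF$ inherit descent data. This reduces us to a single representation of $LJ_a=(P\times Q^\vee)_R$. Such a representation consists of commuting actions: a coaction of $\OO(P)$ and an action of $\OO(Q)$. Equivalently, it is a discrete module over the functions on $(P^\vee\times Q)_R=L\dJ_a$. So it is in the image.

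In general we may assume that $a\in\cA(R)$. On both sides, sheaves over $R$ are $R$-modules in sheaves over $\cA$. By full faithfulness, it suffices to show that the underlying sheaf of $\cF$ over $\cA$ is in the image.

By quasi-compactness, there is an $m$ such that $\Spec R$ maps to the open set $U\subset\Spec A_m$ where $\Delta\not\equiv0$ modulo $t^{m+1}$. Thus $\cF=\cF\otimes_{A_m}R\Gamma(U,\OO)$. The Cousin complex builds $R\Gamma(U,\OO)$ from residue fields of points of $U$, using finitely many cones and filtered unions of finite extensions. Tensor products over $A_m$ have uniformly bounded amplitude. So it suffices to treat $\cF\otimes_{A_m}k'$ for a geometric point $\Spec k'\to U$. This is a sheaf over the tame ring $R'=k'\otimes_{A_m}A$. It remains to check that the tautological $a\in\fc(R'\series t)$ is isotrivial.

Modulo $t^{m+1}$, the point $a$ agrees with some $a'\in\fc(k'\series t)$. Write $a'=\chi(h')$ with $h'\in\ft(k'\series s)$ and $s^d=t$. Then $h'(\zeta s)=wh'(s)$ for some $w\in W$. The Jacobian $j$ of $\ft\to\fc$ has square proportional to $\Delta$, so $a\equiv a'$ modulo $sj(h')^2$. By Newton's lemma, there is a unique $h\equiv h'$ modulo $sj(h')$ with $\chi(h)=a$. It lies in $\ft^{rs}(R'\lseries s)$, and uniqueness gives $h(\zeta s)=wh(s)$.
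\end{proof}

\subsection{Geometric 1-duality}

\begin{corollary}\label{cor:pic}
Let $R$ be tame and let $a$ be generically regular semisimple. Then $x\mapsto\cP_x$ identifies $L\dJ_a(R)$ with the group of line bundles on $\cM_a$ trivialized along the Kostant section.
\end{corollary}
\begin{proof}
By Theorems \ref{thm:ff} and \ref{thm:surj}, such a line bundle is $\Phi N$ for a unique bounded below $N$ with $\Gamma(N)=R$. This $N$ is a discrete $\OO(L\dJ_a)$-module structure on $R$, that is, an $R$-point $x$ of $L\dJ_a$. Its transform is $\cP_x$.
\end{proof}

\appendix
\section{Descent for isotrivial families}

\subsection{Loop groups of tori}\label{ss:tori}

Let $k'\supset k$ be algebraically closed and let $R$ be a $k'$-algebra. Let $s^d=t$, and let $\zeta$ be a primitive $d$th root of unity. Call $a\in\fc(R\lseries t)$ \emph{isotrivial} if, for some such data, $a=\chi(h)$ with $h\in\ft^{rs}(R\lseries s)$ and $h(\zeta s)=wh(s)$ for some $w\in W$.

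In this case $J_a$ and $\dJ_a$ are pulled back from dual tori over $k'\lseries t$. Write $L_s$ for loops in the variable $s$. Then $LJ_a=(L_sT)^\sigma$ and $L\dJ_a=(L_s\dT)^\sigma$, where $\sigma$ acts through $\zeta$ and $w$.

\begin{lemma}\label{lem:tori}
If $a$ is isotrivial, then $\langle-,-\rangle$ is perfect. Moreover, $LJ_a=(P\times Q^\vee)_R$ and $L\dJ_a=(P^\vee\times Q)_R$, where $P,Q$ are affine commutative $k'$-groups whose coordinate rings have countable dimension.
\end{lemma}
\begin{proof}
The group $L_sT$ is the $\sigma$-stable product of $T\cdot s^\Lambda$, a pro-vector group, and a formal vector group. The invariants of the first factor form a split extension of a lattice by a diagonalizable group. This gives the decomposition of $LJ_a$. It remains to show that $L\dJ_a\to(LJ_a)^\vee$ is an isomorphism.

Let $\nu:L_sT\to LJ_a$ be the norm. We claim that $\langle\nu x,y\rangle=\langle x,y\rangle_s$ for $y\in L\dJ_a$, where the right side is the Contou-Carr\`ere pairing in $s$. The $d$th powers agree, since
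\[
\langle\nu x,y\rangle^d=\langle\nu x,y\rangle_s=\langle x,y\rangle_s^d.
\]
So the ratio is locally constant, and we may check the claim at geometric points. There it follows from the identity $c(\nu x,y)=\operatorname{Nm}c(x,y)$ in $K_2$ and the compatibility of tame symbols with norms. By Lemma \ref{lem:sheaf}, applied to the torus in which $x$ varies, this identity can be checked over a splitting field. There it is the bilinearity of $c$.

A character of $LJ_a$ which is trivial on the image of $\nu$ is killed by $d$, hence locally constant. The map $\nu$ is surjective on geometric points, since tori over $k'\lseries t$ have trivial $H^1$. So such a character is trivial.

Thus $\nu^\vee$ embeds $(LJ_a)^\vee$ into $(L_s\dT)^\sigma=L\dJ_a$. By the claim, $\nu^\vee$ is left inverse to $L\dJ_a\to(LJ_a)^\vee$. So both maps are isomorphisms.
\end{proof}

\subsection{Descent}

Let $a$ be isotrivial and let $\gamma\in Y_a(B)$. Let $I\subset LG_B$ be the ind-scheme of elements conjugating $\kappa(a)$ to $\gamma$. This is the loop space of a $J_a$-torsor over $B\lseries t$, and it need not have sections \'etale locally on $\Spec B$. We use two results of Bouthier and \v Cesnavi\v cius \cite[\S2.1 and Theorem 3.2.4]{BC22}:
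\begin{itemize}
\item[(B1)] $H^1(B\lseries t,J_a)$ may be computed with the Henselization of $B[t]$ along $t$ in place of $B\series t$. So it commutes with filtered colimits in $B$.
\item[(B2)] This group vanishes if $B$ is a seminormal strictly Henselian local ring.
\end{itemize}

Let $I'$ be the functor of splittings of the extension $\cP_\gamma$ of $L\dJ_a$. Proposition \ref{prop:P}(2) gives a map $I\to I'$.

\begin{lemma}\label{lem:splittings}
The map $I\to I'$ is an isomorphism.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:tori}, it is a map of pseudo-torsors under $LJ_a$. So it is injective, and it is bijective wherever $I$ has a point. Fix $\xi\in I'(B)$. Call a $B$-algebra $C$ \emph{good} if $I(C)\ne\emptyset$, or equivalently if $\xi_C\in I(C)$. We must show that $B$ is good.

Goodness descends along \'etale covers, since $I$ is a sheaf. It lifts along surjections with nilpotent kernel, by smoothness of the torsor. By (B1), it passes from a filtered colimit to one of its terms. So we may assume that $B$ is reduced and strictly Henselian.

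The seminormalization of $B$ is good by (B2). It is a filtered union of finite towers of extensions $C\subset C[b]$ with $b^2,b^3\in C$ \cite{Swa80}. So it suffices to show that $C$ is good if $C[b]$ is.

Put $\mathfrak a=b^2C[b]$, an ideal of both rings. The map $C/\mathfrak a\to C[b]/(b)$ is surjective with square-zero kernel, so $C/\mathfrak a$ is good. The preimages of $\xi$ over $C[b]$ and over $C/\mathfrak a$ agree over $C[b]/\mathfrak a$. As $I$ is ind-affine, they glue to a point over
\[
C=C[b]\times_{C[b]/\mathfrak a}C/\mathfrak a.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:descent}
If $a$ is isotrivial, then $\QCoh(\cM_a)\to\QCoh(BLJ_a)$ is fully faithful.
\end{proposition}
\begin{proof}
The fiber of $BLJ_a\to\cM_a$ over $\gamma$ is the colimit of the \v Cech nerve of $I\to\Spec B$. So it suffices to show, for every complex $M$ of $B$-modules, that
\[
M\to\operatorname{Tot}\varprojlim\big(M\otimes^L_B\OO(I)^{\otimes(\bullet+1)}\big)
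\]
is an isomorphism. Here $\OO(I)$ is a pro-module, and its tensor powers are underived. If $B\to\OO(I)$ has a $B$-linear retraction, then the augmented Amitsur complex of pro-modules is contractible, and the assertion follows.

By Lemma \ref{lem:splittings}, $I=I_1\times_BI_2$, where $I_1$ and $I_2$ classify splittings of $\cP_\gamma$ over $P^\vee$ and over $Q$. We construct a retraction for each factor.

Write $P^\vee$ as the union of a sequence of finite $k'$-schemes $V_i$ containing the unit. Then
\[
I_1=\Spec\colim_i\Gamma(V_{i,B},\cP_\gamma)^\vee.
\]
Successive lifting produces compatible sections of $\cP_\gamma$ on the $V_{i,B}$ with value $1$ at the unit. They define a retraction.

The coalgebra $E=\Gamma(Q_B,\cP_\gamma)$ is projective over $B$, and $I_2$ is the functor of its grouplike elements. By the linear duality for Mittag-Leffler modules \cite[\S\S2.5, 3.1]{AM25}, $\OO(I_2)$ is the pro-module $E^\vee$. Any element of $E$ with counit $1$ defines a retraction.
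\end{proof}

\begin{thebibliography}{BFM05}

\bibitem[AF16]{AF16} D. Arinkin and R. Fedorov, \emph{Partial Fourier--Mukai transform for integrable systems with applications to Hitchin fibration}, Duke Math. J. 165 (2016).

\bibitem[AM25]{AM25} D. Arinkin and J. Mundinger, \emph{Cartier duality via Mittag-Leffler modules}, arXiv:2512.13856.

\bibitem[Ari11]{Ari11} D. Arinkin, \emph{Cohomology of line bundles on compactified Jacobians}, Math. Res. Lett. 18 (2011).

\bibitem[B\v C22]{BC22} A. Bouthier and K. \v Cesnavi\v cius, \emph{Torsors on loop groups and the Hitchin fibration}, Ann. Sci. \'Ec. Norm. Sup\'er. 55 (2022).

\bibitem[BD]{BD} A. Beilinson and V. Drinfeld, \emph{Quantization of Hitchin's integrable system and Hecke eigensheaves}, preprint.

\bibitem[BFM05]{BFM05} R. Bezrukavnikov, M. Finkelberg, and I. Mirkovi\'c, \emph{Equivariant homology and $K$-theory of affine Grassmannians and Toda lattices}, Compos. Math. 141 (2005).

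\bibitem[BM21]{BM21} B. Bhatt and A. Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).

\bibitem[BrD01]{BrD01} J.-L. Brylinski and P. Deligne, \emph{Central extensions of reductive groups by $K_2$}, Publ. Math. IH\'ES 94 (2001).

\bibitem[Con94]{Con94} C. Contou-Carr\`ere, \emph{Jacobienne locale, groupe de bivecteurs de Witt universel, et symbole mod\'er\'e}, C. R. Acad. Sci. Paris 318 (1994).

\bibitem[Del91]{Del91} P. Deligne, \emph{Le symbole mod\'er\'e}, Publ. Math. IH\'ES 73 (1991).

\bibitem[DFP26]{DFP26} G. Dhillon, R. Fedorov, and T. Pantev, \emph{On the local Langlands duality for Hitchin systems}, arXiv:2612.34445.

\bibitem[EM]{EM} E. Elmanto and M. Morrow, \emph{Motivic cohomology of equicharacteristic schemes}, arXiv:2309.08463.

\bibitem[FG10]{FG10} E. Frenkel and D. Gaitsgory, \emph{Weyl modules and opers without monodromy}, Progr. Math. 279 (2010).

\bibitem[FGT08]{FGT08} S. Fishel, I. Grojnowski, and C. Teleman, \emph{The strong Macdonald conjecture and Hodge theory on the loop Grassmannian}, Ann. of Math. 168 (2008).

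\bibitem[FT13]{FT13} E. Frenkel and C. Teleman, \emph{Geometric Langlands correspondence near opers}, J. Ramanujan Math. Soc. 28A (2013).

\bibitem[GO15]{GO15} S. Gorchinskiy and D. Osipov, \emph{A higher-dimensional Contou-Carr\`ere symbol: local theory}, Sb. Math. 206 (2015); arXiv:1505.03829.

\bibitem[GR14]{GR14} D. Gaitsgory and N. Rozenblyum, \emph{DG indschemes}, Contemp. Math. 610 (2014).

\bibitem[Kum02]{Kum02} S. Kumar, \emph{Kac--Moody groups, their flag varieties and representation theory}, Progr. Math. 204 (2002).

\bibitem[Mus01]{Mus01} M. Musta\c t\u a, \emph{Jet schemes of locally complete intersection canonical singularities}, with an appendix by D. Eisenbud and E. Frenkel, Invent. Math. 145 (2001).

\bibitem[Ng\^o10]{Ngo10} B. C. Ng\^o, \emph{Le lemme fondamental pour les alg\`ebres de Lie}, Publ. Math. IH\'ES 111 (2010).

\bibitem[Swa80]{Swa80} R. Swan, \emph{On seminormality}, J. Algebra 67 (1980).

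\bibitem[Wei13]{Wei13} C. Weibel, \emph{The $K$-book}, Grad. Stud. Math. 145 (2013).

\end{thebibliography}

\end{document}
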